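\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[A Tits alternative in infinite dimension]{A Tits alternative for CAT(0) cube complexes of infinite dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study groups acting on CAT(0) cube complexes which are locally of finite dimension, for example on proper complexes. The Tits alternative is known when the dimension of the whole complex is finite. A proper complex of infinite dimension can have parabolic isometries, and it can carry a free action of Thompson's group $F$, which has no non-abelian free subgroup and is not virtually solvable. We show that a geometric form of the alternative still holds. A finitely generated group acting without a fixed point either contains a non-abelian free group with quasi-isometrically embedded orbits, or has a subgroup of finite index which fixes a point at infinity and maps onto $\Z$. We deduce that no group of intermediate growth acts properly on such a complex. The free subgroup comes from a theorem valid in every CAT(0) cube complex: it exists as soon as a symmetric random walk escapes at positive speed.
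\end{abstract}
\maketitle

\renewcommand{\thefootnote}{}
\footnote{2020 \emph{Mathematics Subject Classification}: 20F65, 20F67, 60B15.}

\section{Introduction}

Groups of isometries of a non-positively curved space $X$ are expected to be of two kinds:
\begin{itemize}
\item groups which contain a free group of rank two;
\item {\it elementary} groups, which have a finite orbit in $X$ or in the visual boundary $\partial X$.
\end{itemize}

Caprace and Sageev \cite{CS}, extending a theorem of Sageev and Wise \cite{SW}, proved that every group acting on a finite-dimensional CAT(0) cube complex is of one of these kinds. A group which is not of the first kind is then virtually an extension of a locally elliptic group by a free abelian group (see \cite{CS} and Caprace's appendix to \cite{CFI}). The proofs rely on the bound on the dimension.

Many natural complexes are proper but have infinite dimension. This is the case for the complexes which Farley associated to Thompson's groups $F$, $T$ and $V$ \cite{F1,F2}, and for the complexes of the Neretin groups \cite{GLU}. The finite-dimensional theory does not carry over to them. Algom-Kfir, Wajnryb and Witowicz \cite{AWW} found an element of $F$ which acts on Farley's complex as a parabolic isometry. The group $F$ acts freely, has no non-abelian free subgroup \cite{BS}, and is not virtually solvable. Still, $F$ is elementary, since it fixes an arc at infinity \cite{F3}. For an amenable group such behaviour is predicted by the theorem of Adams and Ballmann \cite{AB}, but $F$ is not amenable \cite{O,KL}. This leads to the following problem.\par\smallskip

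{\bf Question.} Is every finitely generated group acting on a proper CAT(0) cube complex of one of the two kinds?\par\smallskip

We show that the answer is affirmative, and that it is enough for the complex to be locally of finite dimension. We also show that a finitely generated group which acts without a fixed point and contains no free group of rank two has a subgroup of finite index mapping onto $\Z$. So two features of $F$, its fixed points at infinity and its infinite abelianization, are shared up to finite index by all such groups. A local assumption cannot be avoided, because free Burnside groups act with unbounded orbits on CAT(0) cube complexes \cite{Os}.

The closest earlier results in infinite dimension are the following. Genevois, Lonjou and Urech \cite{GLU} proved that a finitely generated group of elliptic isometries of a complex without infinite cubes has a fixed point. Hurtado and Militon \cite{HM} proved that a subgroup of $V$ contains a free group of rank two or has a finite orbit on the Cantor set.

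Our proof divides according to the drift of a symmetric random walk. The main new step is that positive drift produces a free subgroup, in any CAT(0) cube complex. (In finite dimension the drift of a non-elementary action is known to be positive \cite{FLM}.) When the drift is zero we follow the method of Izeki \cite{I}, who obtained in this case a fixed point at infinity or an invariant flat in proper and in finite-dimensional CAT(0) spaces. See \cite{HIJKW} for a related use of random walks in the study of torsion groups.\par\medskip

Section 2 fixes the notation and contains the precise statement of the main result, Theorem \ref{main}. Free subgroups are constructed in Section 3 (Theorem \ref{drift}). In Section 4 we study certain infinite sequences of half-spaces, called tails, and their stabilizers. In Section 5 we show that zero drift gives a tail with a finite orbit, and we deduce Theorem \ref{main}.

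\section{Preliminaries}

Let $X$ be a CAT(0) cube complex of any dimension and let $d$ be its CAT(0) metric. Groups act by cubical automorphisms. For the standard facts below see \cite{BH}, \cite{CS} and the appendices of \cite{L}.

A hyperplane divides $X$ into two open {\em half-spaces}. If $H$ is a half-space then $H$ and $X-H$ are convex, so the function
$$f_H(y)=d(y,X-H)$$
is convex and 1-Lipschitz. Let $u_H:X\to[0,1]$ be the function which is affine on each cube, equals 1 at the vertices of $H$ and equals 0 at the other vertices. It is 1-Lipschitz. The closure of the set $\{0<u_H<1\}$ is the {\em carrier} of the hyperplane. It is convex and isometric to the product of the hyperplane with $[0,1]$, and $u_H$ is the second coordinate. If $H$ and $K$ are disjoint half-spaces with different hyperplanes then $u_Hu_K=0$.

A {\em chain} is a set of half-spaces totally ordered by inclusion. Two half-spaces are {\em transverse} if their hyperplanes are different and meet. A half-space is {\em adjacent} to a vertex $v$ if it is maximal among the half-spaces not containing $v$. These half-spaces correspond to the edges at $v$, and every half-space not containing $v$ lies in one of them. Two of them are either disjoint or transverse, and any finite number of pairwise transverse ones span a cube at $v$.

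We call $X$ {\em locally finite-dimensional} if for each vertex $v$ the dimensions of the cubes containing $v$ are bounded by a number $D(v)$. Proper complexes and finite-dimensional complexes have this property. It implies that $X$ is complete (\cite{L}, Appendix A), so a group without a fixed point has unbounded orbits.

By an {\em undistorted free subgroup} of a group acting on $X$ we mean a free subgroup of rank two whose orbit map into $(X,d)$ is a quasi-isometric embedding. Our main result is the following.

\begin{theorem}\label{main}
Let a finitely generated group $G$ act without a fixed point on a locally finite-dimensional CAT(0) cube complex $X$. Then at least one of the following holds.
\begin{enumerate}
\item $G$ contains an undistorted free subgroup.
\item A subgroup of finite index in $G$ fixes a point of $\partial X$ and maps onto $\Z$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
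Let a finitely generated group $G$ act with finite vertex stabilizers on a locally finite-dimensional CAT(0) cube complex.
\begin{enumerate}
\item If $G$ is infinite then it contains a free group of rank two or virtually maps onto $\Z$.
\item $G$ contains a free semigroup of rank two or is virtually abelian. In particular $G$ does not have intermediate growth.
\end{enumerate}
\end{corollary}

The infinite dihedral group shows that the passage to a subgroup of finite index is necessary. Because of $F$, the second case of Corollary \ref{cor}(1) cannot be replaced by virtual solvability.

We need two elementary lemmas. The second one is close to an argument in \cite{GLU}.

\begin{lemma}\label{basic}
\begin{enumerate}
\item Let $\Gamma_1,\dots,\Gamma_m$ be non-empty chains without common members. Suppose that all their members contain a point $z$ and none contains a point $y$. Then
$$d(y,z)^2\ge\sum_i(|\Gamma_i|-1)^2.$$
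If $y$ and $z$ are vertices then $|\Gamma_i|-1$ can be replaced by $|\Gamma_i|$.
\item Let $c$ be a unit speed geodesic which leaves a vertex $v$ through a cube of dimension at most $D$. Then some half-space $K$ adjacent to $v$ satisfies $f_K(c(t))\ge t/\sqrt D-1/2$ for all $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $\Phi_i=\sum_{H\in\Gamma_i}u_H$. On a given cube each $\Phi_i$ is constant or is a coordinate plus a constant, and different $i$ use different coordinates. So $(\Phi_1,\dots,\Phi_m):X\to\mathbb R^m$ is 1-Lipschitz. We have $\Phi_i(y)\le 1/2$ and $\Phi_i(z)\ge|\Gamma_i|-1/2$. For vertices the values are $0$ and $|\Gamma_i|$.

(2) Some coordinate $u_K$ of the cube grows along $c$ at a speed $\beta\ge1/\sqrt D$. The carrier is a product, so this speed is constant until $u_K$ reaches 1. Hence $f_K(c(t))=\beta t-1/2$ when $1/2\le\beta t\le1$. The claim follows because $f_K$ is convex and non-negative.
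\end{proof}

For vertices $v,w$ let $d_1(v,w)$ be the number of half-spaces which contain $w$ but not $v$, and let $d_\infty(v,w)$ be the largest size of a chain of such half-spaces. Both are metrics, and
\begin{equation}\label{metrics}
d_\infty\le d\le\sqrt{d_1d_\infty}.
\end{equation}
The first inequality is a case of Lemma \ref{basic}. For the second, start at $v$ and cross at each step all half-spaces which contain $w$ and are adjacent to the current vertex. This is the normal cube path of \cite{NR}. It consists of $d_\infty(v,w)$ cubes whose dimensions add up to $d_1(v,w)$, and we apply the Cauchy--Schwarz inequality to their diagonals.

\begin{lemma}\label{chains}
Let $X$ be locally finite-dimensional. Let $\cS$ be a family of pairwise intersecting half-spaces such that every half-space containing a member of $\cS$ is in $\cS$. If no vertex lies in all members of $\cS$ then $\cS$ contains arbitrarily long chains.
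\end{lemma}

\begin{proof}
Start at any vertex $v_0$. The members of $\cS$ adjacent to a vertex $v_i$ form a non-empty set. They are pairwise transverse, so there are finitely many and they span a cube. Let $v_{i+1}$ be its opposite vertex.

Let $K\in\cS$ be adjacent to $v_{i+1}$. It does not contain $v_i$, since otherwise it would be the half-space opposite to a member of $\cS$. It is not adjacent to $v_i$, since $v_{i+1}\notin K$. So $K$ is strictly contained in a half-space adjacent to $v_i$, which is again in $\cS$. Repeating this we get a chain with $i+2$ members.
\end{proof}

\section{Free subgroups from random walks}

In this section $X$ is an arbitrary CAT(0) cube complex, $x_0$ is a vertex and $G$ is a countable group acting on $X$. Let $\mu$ be a symmetric probability measure on $G$ with $\sum_g\mu(g)d_1(x_0,gx_0)<\infty$. Let $Z_n$ be the product of $n$ independent elements with law $\mu$. The {\em drift} of $\mu$ is the limit of $\mathbb E\,d(x_0,Z_nx_0)/n$. It does not change if $x_0$ is replaced by another point of $X$.

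\begin{theorem}\label{drift}
If the drift of $\mu$ is positive then $G$ contains an undistorted free subgroup.
\end{theorem}

Positive drift controls products of independent elements, while a long word in two generators repeats its letters. We therefore look for a reason for a product to be long which involves only consecutive letters and takes boundedly many forms. The next lemma provides the bound.

\begin{lemma}\label{net}
Let $P$ be a finite non-empty partially ordered set and let $\eps>0$. There is a subset $A\subset P$ with $|A|\le4/\eps^2$ such that every totally ordered subset $\Gamma$ with $|\Gamma|\ge\eps|P|$ satisfies $\min\Gamma\le a\le\max\Gamma$ for some $a\in A$.
\end{lemma}

\begin{proof}
Suppose $a_1,\dots,a_{j-1}$ have been chosen and the condition fails for some $\Gamma_j$. Let $a_j$ be a middle element of $\Gamma_j$ and put
$$Q_j=\{(p,q)\in\Gamma_j\times\Gamma_j: p\le a_j\le q\}.$$
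Then $|Q_j|\ge(\eps|P|/2)^2$. If $Q_j$ met $Q_i$ for some $i<j$ then $a_i$ would lie between two elements of $\Gamma_j$, contrary to the choice of $\Gamma_j$. So the $Q_j$ are disjoint subsets of $P\times P$ and the process stops after at most $4/\eps^2$ steps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{drift}]
By Kingman's subadditive ergodic theorem $d_1(x_0,Z_nx_0)/n$ and $d_\infty(x_0,Z_nx_0)/n$ converge almost surely to finite constants $\lambda_1$ and $\lambda$, and $d(x_0,Z_nx_0)/n$ converges to the drift. By (\ref{metrics}) we have $\lambda>0$. Put
$$\eps=\frac{\lambda}{4\lambda_1},\qquad k=\lceil4/\eps^2\rceil,\qquad \ell=2^{k+1}.$$
By Ramsey's theorem there is $M$ such that every colouring of the pairs in $\{1,\dots,M\}$ with $2^{8k^2}$ colours has a monochromatic subset of size $\ell$. None of these numbers depends on $n$.

Let $w_1,\dots,w_M$ be independent copies of $Z_n$. A {\em letter} is a symbol $w_i^{\pm1}$. It has an index $i$ and a sign. A word is {\em simple} if it has at most $\ell$ letters and their indices are all different. Since $\mu$ is symmetric, a simple word of length $q$ has the law of $Z_{qn}$. There are finitely many simple words. So we can fix a large $n$ and values of $w_1,\dots,w_M$ such that
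\begin{equation}\label{typical}
d_1(x_0,sx_0)\le2\lambda_1n,\qquad |d_\infty(x_0,ux_0)-q\lambda n|\le\frac{\lambda n}{2\ell}
\end{equation}
for every letter $s$ and every simple word $u$ of length $q$.

For a letter $s$ let $P(s)$ be the set of half-spaces which contain $sx_0$ but not $x_0$, ordered by inclusion. Let $A_1(s),\dots,A_k(s)$ be a list of elements of $P(s)$, with repetitions allowed, which includes the subset given by Lemma \ref{net}. A {\em thread} of a word $u=s_1\cdots s_q$ is a sequence $p_1,\dots,p_q\in\{1,\dots,k\}$ such that
$$A_{p_i}(s_i)\supsetneq s_iA_{p_{i+1}}(s_{i+1})\qquad\text{for } 1\le i<q.$$
Write $u_i=s_1\cdots s_i$ and $u_0=1$. The condition says that the half-spaces $u_{i-1}A_{p_i}(s_i)$ are strictly decreasing. The first of them does not contain $x_0$ and the last contains $ux_0$. Hence
\begin{equation}\label{long}
\text{if $u$ has a thread then } d(x_0,ux_0)\ge q.
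\end{equation}

We first show that every simple word has a thread. Let $\Gamma$ be a chain of $d_\infty(x_0,ux_0)$ half-spaces containing $ux_0$ but not $x_0$. Let $h_i$ be the number of members of $\Gamma$ containing $u_ix_0$. Then $h_i-h_{i-1}\le d_\infty(x_0,s_ix_0)$ and these differences add up to $|\Gamma|$. By (\ref{typical}) each of them satisfies
$$h_i-h_{i-1}\ge\lambda n-q\frac{\lambda n}{2\ell}\ge\frac{\lambda n}2\ge\eps|P(s_i)|.$$
So $\Gamma$ is divided into $q$ consecutive blocks, where the $i$-th block lies in $u_{i-1}P(s_i)$ and has at least $\eps|P(s_i)|$ members. Some $u_{i-1}A_{p_i}(s_i)$ lies between the extreme members of this block. The numbers $p_i$ form a thread.

We now make the letters indistinguishable. For letters $s,s'$ let
$$R(s,s')=\{(p,p'): A_p(s)\supsetneq sA_{p'}(s')\}\subset\{1,\dots,k\}^2.$$
Colour a pair $i<j$ by the list of the eight relations $R(w_i^{\pm1},w_j^{\pm1})$ and $R(w_j^{\pm1},w_i^{\pm1})$. Keep a monochromatic set of $\ell$ indices and rename them $1,\dots,\ell$ in increasing order. Call a word in these letters {\em admissible} if consecutive letters have different indices. Its {\em pattern} records the sign of each letter and records whether the index goes up or down at each step. The existence of a thread depends only on the pattern.

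We claim that every admissible word has a thread. If not, take a shortest pattern without a thread, and let $q$ be its length. Let $T_i\subset\{1,\dots,k\}$ be the set of last terms of the threads of its prefix of length $i$, and let $e_i$ be the $i$-th sign. The set $T_{i+1}$ is determined by $T_i$, $e_i$, $e_{i+1}$ and the direction of the step. If $(T_i,e_i)=(T_j,e_j)$ with $i<j$ then we can delete the steps between $i$ and $j$ and get a shorter pattern without a thread. So these pairs are different and $q\le2^{k+1}=\ell$. Every sequence of ups and downs is realized by a permutation, hence our pattern is the pattern of a simple word. This contradiction proves the claim.

Finally let $a=w_1w_2$ and $b=w_3w_4$. A reduced word of length $m$ in $a^{\pm1},b^{\pm1}$ is an admissible word of length $2m$. By (\ref{long}) it moves $x_0$ by at least $2m$. So $a$ and $b$ generate an undistorted free subgroup.
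\end{proof}

\section{The action of $G$ on tails}

In this section $X$ is complete and $G$ is a group acting on $X$.

\subsection{Tails}

\begin{definition}
Let $g\in G$ and let $H$ be a half-space with $gH\subsetneq H$. The sequence $\alpha=(\alpha_n)_{n\ge0}$ with $\alpha_n=g^nH$ is a {\em periodic chain}. Two periodic chains are equivalent if every member of each contains a member of the other. The class of $\alpha$ is called a {\em tail} of $g$.
\end{definition}

Tails are a periodic version of the boundary sets of Hagen \cite{H}. The group $G$ acts on periodic chains and on tails, and $g$ fixes each of its tails. Let $N_\alpha(y)$ be the number of members of $\alpha$ which contain $y$. By Lemma \ref{basic} this number is finite and
\begin{equation}\label{lip}
|N_\alpha(y)-N_\alpha(z)|\le d(y,z)+1.
\end{equation}

\begin{lemma}\label{packing}
If $\alpha^1,\dots,\alpha^m$ represent different tails then there is a constant $C$ such that $\sum_iN_{\alpha^i}(y)^2\le(d(x_0,y)+C)^2$ for all $y\in X$.
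\end{lemma}

\begin{proof}
Two periodic chains with infinitely many common members are equivalent. So after removing finitely many members we get chains which have no common members and whose members do not contain $x_0$. Apply Lemma \ref{basic}(1).
\end{proof}

For a subgroup $L\subset G$ let $\Theta(L)$ be the set of those tails of elements of $L$ which have a finite $L$-orbit.

\begin{lemma}\label{finite}
If $L$ is finitely generated then $\Theta(L)$ is finite.
\end{lemma}

\begin{proof}
If $g\in L$ and $gH\subsetneq H$ then $H$ separates two points of $Lx_0$. So an $L$-translate of $H$ separates $x_0$ from its image under a generator, and there are finitely many $L$-orbits of such $H$. It remains to show that two periodic chains $\alpha=(g^nH)$ and $\alpha'=(g'^nH)$ which start with the same $H$ and represent elements of $\Theta(L)$ are equivalent. Some power $g^m$, $m>0$, fixes the tail of $\alpha'$. The chain $g^{mj}\alpha'$ starts with $\alpha_{mj}$ and is equivalent to $\alpha'$, so $\alpha_{mj}$ contains a member of $\alpha'$ for every $j$. The same holds with $\alpha$ and $\alpha'$ exchanged.
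\end{proof}

\subsection{The stabilizer of a tail}

Let $\theta$ be a tail, represented by $\alpha=(g^nH)$, and let $G_\theta$ be its stabilizer. The homomorphism in the next lemma is a transfer character, as in Caprace's appendix to \cite{CFI}.

\begin{lemma}\label{character}
There is a homomorphism $\chi_\theta:G_\theta\to\Z$ which is positive on every element having $\theta$ as a tail. For each $h\in G_\theta$ the function $N_\alpha(hy)-N_\alpha(y)$ is bounded on $X$.
\end{lemma}

\begin{proof}
Let $\cU_n$ be the set of half-spaces $K$ with $\alpha_m\subset K\subset\alpha_n$ for some $m$. These sets decrease, their intersection is empty and $g\,\cU_n=\cU_{n+1}$. So $\cU_0$ is the disjoint union of the sets $g^jB$, $j\ge0$, where $B=\cU_0-\cU_1$. We have $H\in B$. Every $K\in\cU_0$ separates two points of $\langle g\rangle x_0$, so $\cU_0$ meets finitely many $\langle g\rangle$-orbits. Each orbit meets $B$ at most once. Hence $B$ is finite and every $\cU_n$ is cofinite in $\cU_0$.

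Let $\alpha'$ be another representative of $\theta$, with the corresponding sets $\cU'_n$. Choose $p,q$ with $\alpha_p\subset\alpha'_q\subset\alpha_0$. Then $\cU_p\subset\cU'_q\subset\cU_0$, so $\cU_0$ and $\cU_0'$ differ by a finite set. This applies in particular to $\alpha'=h\alpha$ for $h\in G_\theta$. Therefore
$$\chi_\theta(h)=|\cU_0-h\,\cU_0|-|h\,\cU_0-\cU_0|$$
defines a homomorphism which does not depend on the representative, and $\chi_\theta(g)=|B|>0$.

There is $m$ such that $\alpha_{j+m}\subset g^jK\subset\alpha_j$ for all $K\in B$ and $j\ge0$. So the number of members of $\cU_0$ containing $y$ differs from $|B|N_\alpha(y)$ by a bounded amount. This gives the last statement, since $\cU_0$ and $h^{-1}\cU_0$ differ by a finite set.
\end{proof}

\begin{lemma}\label{boundary}
The group $G_\theta$ fixes a point of $\partial X$.
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the space of geodesic rays of constant speed, zero speed included, up to bounded distance. Give it the metric
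$$\rho(c,c')=\lim_{t\to\infty}d(c(t),c'(t))/t.$$
This is the Euclidean cone over the Tits boundary, and it is a complete CAT(0) space (\cite{BH}, II.9.13 and II.3.14). The group $G$ acts on it by isometries fixing the apex. Put
$$r_\alpha(c)=\liminf_{t\to\infty}N_\alpha(c(t))/t.$$
This function on $\mathcal T$ is 1-Lipschitz by (\ref{lip}) and $G_\theta$-invariant by Lemma \ref{character}. So $\mathcal C=\{r_\alpha\ge1\}$ is a closed $G_\theta$-invariant set which misses the apex.

The set $\mathcal C$ is convex. Indeed let $c''$ be the midpoint of $c,c'\in\mathcal C$ and let $m_t$ be the midpoint of $c(t)$ and $c'(t)$. The CAT(0) inequality gives $d(c''(t),m_t)=o(t)$. Half-spaces are convex, so $N_\alpha(m_t)$ is at least the smaller of $N_\alpha(c(t))$ and $N_\alpha(c'(t))$. Hence $c''\in\mathcal C$.

The set $\mathcal C$ is not empty. For $v\in H$ we have $N_\alpha(g^nv)>n$, so $\lim d(v,g^nv)/n>0$. By a theorem of Karlsson and Margulis \cite{KM}, for such an isometry of a complete CAT(0) space there is a ray $c$ of constant speed with $d(g^nv,c(n))=o(n)$. This ray is in $\mathcal C$.

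The point of $\mathcal C$ nearest to the apex is fixed by $G_\theta$, and so is its endpoint in $\partial X$.
\end{proof}

We keep the notation $\rho$ and $r_\alpha$, and we view $\partial X$ as the set of unit speed rays in $\mathcal T$.

\section{Actions with zero drift}

From now on $X$ is locally finite-dimensional and $G$ is a finitely generated group acting on $X$ without a fixed point. Fix a symmetric probability measure $\mu$ on $G$ which is positive on every element and satisfies $\sum_g\mu(g)d_1(x_0,gx_0)^2<\infty$.

\begin{proposition}\label{zero}
If the drift of $\mu$ is zero then $\Theta(G)$ is not empty.
\end{proposition}

Half-spaces of a convex subcomplex extend to half-spaces of $X$ with the same inclusions. So in the proof we may replace $X$ by an invariant convex subcomplex. The smallest convex subcomplex containing the orbit of a vertex has finitely many orbits of hyperplanes, because $G$ is finitely generated. We replace $X$ by such a subcomplex with the least number of orbits. Then every hyperplane separates two points of every vertex orbit. This has two consequences.
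\begin{itemize}
\item[(A)] No vertex lies in all translates of a half-space.
\item[(B)] If $\cS$ satisfies the assumptions of Lemma \ref{chains} then there are $H\in\cS$ and $g\in G$ with $gH\subsetneq H$, since a long chain has two members in one orbit.
\end{itemize}

The {\em energy} $E(y)=\sum_g\mu(g)d(y,gy)^2$ is a continuous convex function on $X$. If its sublevel sets are bounded then it attains its minimum, because decreasing non-empty bounded closed convex subsets of a complete CAT(0) space have a common point. So there are two cases.

\subsection{The energy is bounded on an unbounded set}

Choose points $y_k$ with $d_k=d(x_0,y_k)\to\infty$ and with $E(y_k)$ bounded. For each $g$ there is $C_g>0$ such that $d(y_k,gy_k)\le C_g$ for all $k$. Fix a non-principal ultrafilter $\omega$ and let
$$\cS=\{H: \lim\nolimits_\omega f_H(y_k)/d_k>0\}.$$
This family is $G$-invariant, its members pairwise intersect, and it is closed under passing to larger half-spaces.

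\begin{lemma}\label{nonempty}
The family $\cS$ is not empty.
\end{lemma}

\begin{proof}
Suppose it is empty and let $D=D(x_0)$. By Lemma \ref{basic}(2) there are half-spaces $K_k$ adjacent to $x_0$ such that
\begin{equation}\label{deep}
f_{gK_k}(y_k)\ge d_k/\sqrt D-1/2-C_g\qquad\text{for all } g\in G.
\end{equation}
Fix $g$. Finitely many half-spaces contain exactly one of $x_0$ and $gx_0$. For $\omega$-almost all $k$ none of them contains $gK_k$, since otherwise one of them would be in $\cS$ by (\ref{deep}). For such $k$ a half-space containing $gK_k$ contains $x_0$ if and only if it contains $gx_0$. As $gK_k$ is adjacent to $gx_0$, it is also adjacent to $x_0$.

Let $g$ run over the ball of radius $D$ in a word metric of $G$. For $\omega$-almost all $k$ the half-spaces $gK_k$ are all adjacent to $x_0$ and all contain $y_k$. Any two are then equal or transverse, so there are at most $D$ different ones. If the orbit of $K_k$ had more than $D$ elements then this ball would produce at least $D+1$ of them. Hence the orbit of $K_k$ is finite. There are finitely many orbits, so only finitely many half-spaces have a finite orbit. Thus $K_k$ is one fixed half-space for $\omega$-almost all $k$, and by (\ref{deep}) it belongs to $\cS$. This is a contradiction.
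\end{proof}

By (A) and (B) there is a periodic chain $\alpha=(g^nH)$ with $H\in\cS$. If $nC_g<f_H(y_k)$ then $g^{-n}y_k\in H$. So $N_\alpha(y_k)\ge f_H(y_k)/C_g$ and the number $r=\lim_\omega N_\alpha(y_k)/d_k$ is positive. For $h\in G$ we have $N_{h\alpha}(y_k)=N_\alpha(h^{-1}y_k)$, so by (\ref{lip}) the chain $h\alpha$ gives the same number $r$. By Lemma \ref{packing} the chains $h\alpha$ represent at most $1/r^2$ tails. This proves Proposition \ref{zero} in the first case.

\subsection{The energy attains its minimum}

Let $x$ minimize $E$. Let $y\in X$ and let $m$ be the midpoint of $[x,y]$. Convexity of the metric gives $2d(m,gm)\le d(y,gx)+d(x,gy)$. Since $\mu$ is symmetric, it follows that
$$E(x)\le E(m)\le\sum_g\mu(g)d(y,gx)^2.$$
So the right side is minimal at $y=x$, and the first variation formula gives
\begin{equation}\label{harmonic}
\sum_g\mu(g)d(x,gx)\cos\angle_x(gx,y)\le0\qquad\text{for all } y\ne x.
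\end{equation}
Here and below the terms with $gx=x$ are omitted. Put
$$J(y)=\sum_g\mu(g)\bigl(d(gx,y)-d(x,y)\bigr).$$
The function $d(\cdot,y)$ is convex on $[x,gx]$, so the number
$$\tau_g(y)=d(gx,y)-d(x,y)+d(x,gx)\cos\angle_x(gx,y)$$
is non-negative. For $y\ne x$ the value $J(y)$ equals $\sum_g\mu(g)\tau_g(y)$ minus the left side of (\ref{harmonic}). Hence $J\ge0$ on $X$.

We call a sequence $y_k$ in the orbit $Gx$ {\em flat} if $d(x,y_k)\to\infty$ and $J(y_k)\to0$. Along a flat sequence the left side of (\ref{harmonic}) tends to 0, and so does each $\tau_g(y_k)$. The expression $\tau_g(y_k)$ also tends to 0 when the angle is replaced by the comparison angle $\overline\angle_x$, by Euclidean geometry. Therefore
\begin{equation}\label{angles}
\overline\angle_x(z,y_k)-\angle_x(z,y_k)\to0\qquad\text{for every } z\in Gx,\ z\ne x.
\end{equation}

\begin{lemma}\label{exists}
There is a sequence $y_k$ such that $gy_k$ is flat for every $g\in G$.
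\end{lemma}

\begin{proof}
Let $L_n=\mathbb E\,d(x,Z_nx)$. Since $\mu$ is symmetric we have
$$L_{n+2}-L_{n+1}=\mathbb E\,J(Z_{n+1}x)=\mathbb E\sum_g\mu(g)J(gZ_nx).$$
The drift is zero, so these non-negative numbers have infimum 0. Hence there are $y_k\in Gx$ with $J(gy_k)\to0$ for every $g$. If this sequence is unbounded we pass to a subsequence. If it is bounded we choose $h_j$ with $d(x,h_jx)\to\infty$ and take $h_jy_{k_j}$, where $k_j$ is so large that $J(gh_jy_{k_j})<1/j$ for the first $j$ elements $g$ in an enumeration of $G$.
\end{proof}

Choose $\eps>0$ so small that the ball of radius $2\eps$ about $x$ is a ball in the Euclidean cone over the link of $x$. For $y\ne x$ in $X\cup\partial X$ let $p(y)$ be the point at distance $\eps$ from $x$ in the direction of $y$. It lies in a cube containing $x$. The next lemma is obvious if $X$ is proper.

\begin{lemma}\label{compact}
If $y_k$ is flat then $p_k=p(y_k)$ has a convergent subsequence.
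\end{lemma}

\begin{proof}
Let $v$ be a vertex of the smallest cube containing $x$ and let $D=D(v)$. The point $p_k$ has coordinates $u_K(p_k)$, where $K$ is adjacent to $v$, and at most $D$ of them are non-zero. Suppose that for every $\delta>0$ only finitely many $K$ satisfy $u_K(p_k)\ge\delta$ for some $k$. Then all $p_k$ lie within $\delta\sqrt D$ of a finite subcomplex, so the sequence is totally bounded and we are done.

Otherwise, after passing to a subsequence, there are $\delta>0$ and different half-spaces $K_k$ adjacent to $v$ with $u_{K_k}(p_k)\ge\delta$ and $u_{K_k}(x)=0$. At most $D$ of them are pairwise transverse, so by Ramsey's theorem we may assume that they are pairwise disjoint. We derive a contradiction.

For points $p,q$ within distance $\eps$ of $x$ write $|p|=d(x,p)$ and
$$\langle q,p\rangle=|q||p|\cos\angle_x(q,p)=\tfrac12\bigl(|q|^2+|p|^2-d(q,p)^2\bigr).$$
Put $\Lambda(p)=\sum_g\mu(g)d(x,gx)\langle p(gx),p\rangle$. Then $\Lambda\le0$ by (\ref{harmonic}), and $\Lambda(p_k)\to0$ by flatness.

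Let $a=u_{K_k}(p_k)$ and let $p'_k$ be obtained from $p_k$ by changing this coordinate to 0. Then $|p_k'|^2=|p_k|^2-a^2$. Let $q$ be a point with $|q|=\eps$ and $u_{K_k}(q)=0$. Let $z$ be the last point of $[q,p_k]$ at which $u_{K_k}$ vanishes, and put $s=d(q,z)$ and $t=d(z,p_k)\le2\eps$. The segment $[z,p_k]$ lies in the carrier, which is a product, so $d(z,p'_k)=\sqrt{t^2-a^2}$. Hence
$$d(q,p'_k)^2\le\bigl(s+\sqrt{t^2-a^2}\bigr)^2\le d(q,p_k)^2-a^2-\frac{sa^2}t,$$
which gives
\begin{equation}\label{gain}
\langle q,p_k\rangle\le\langle q,p'_k\rangle-\frac{s\delta^2}{4\eps}.
\end{equation}

For a fixed $g$ this applies to $q=p(gx)$ for all but at most $D$ values of $k$. So the total weight $\sum\mu(g)d(x,gx)$ of the elements $g$ to which it does not apply tends to 0 as $k\to\infty$. Now write $y_1=g_1x$ and take $q=p_1$ and $k>1$. Since $u_{K_1}u_{K_k}=0$, we have $u_{K_k}(q)=0$ and, by continuity, $u_{K_1}(z)=0$. Thus $s\ge u_{K_1}(q)\ge\delta$. Summing (\ref{gain}) over $g$ and using $\Lambda(p_k')\le0$ we get
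$$\limsup_k\Lambda(p_k)\le-\mu(g_1)\,d(x,g_1x)\,\frac{\delta^3}{4\eps}<0,$$
a contradiction.
\end{proof}

\begin{lemma}\label{bounded}
There is a point $\xi\in\partial X$ whose orbit is totally bounded in the metric $\rho$.
\end{lemma}

\begin{proof}
Let $y_k$ and $y'_l$ be flat sequences and let $c_k$, $c'_l$ be the geodesics from $x$ to these points. We have $d(c_k(t),c'_l(t))\le t\,\overline\angle_x(y_k,y'_l)$. So (\ref{angles}) with $z=y_k$ gives, for fixed $k$ and $t\le d(x,y_k)$,
\begin{equation}\label{cauchy}
\limsup_l d(c_k(t),c'_l(t))\le t\limsup_l\angle_x(y_k,y'_l).
\end{equation}

Take $y_k$ as in Lemma \ref{exists}. By Lemma \ref{compact} we may assume that $p(y_k)$ converges. Then (\ref{cauchy}) with $y'_l=y_l$ shows that $c_k(t)$ is a Cauchy sequence for every $t$. So $y_k$ converges to a point $\xi\in\partial X$, and $gy_k$ converges to $g\xi$. Applying (\ref{cauchy}) to $gy_k$ and $hy_l$ and letting $k\to\infty$ we get
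$$\rho(g\xi,h\xi)\le\angle_x(g\xi,h\xi)\qquad\text{for all } g,h\in G.$$
It remains to show that every sequence $p(g_j\xi)$ has a convergent subsequence. If $k_j$ grows fast enough then $g_jy_{k_j}$ is flat and $p(g_jy_{k_j})$ is within $1/j$ of $p(g_j\xi)$. So this follows from Lemma \ref{compact}.
\end{proof}

Let $c$ be the ray from $x$ to $\xi$, and let $\cS$ now be the family of half-spaces $H$ with $\lim f_H(c(t))/t>0$. The limit does not change if $c$ is replaced by an asymptotic ray. By Lemma \ref{basic}(2), applied to the ray from an arbitrary vertex to $\xi$, no vertex lies in all members of $\cS$. So (B) gives a periodic chain $\alpha=(g^nH)$ with $\sigma=\lim f_H(c(t))/t>0$.

We claim that $r=r_\alpha(\xi)$ is positive. By Lemma \ref{bounded} finitely many points $g^{-n_i}\xi$ form a $\sigma/4$-net in $\langle g\rangle\xi$. Hence the set of integers $n$ with $\rho(g^{-n}\xi,\xi)\le\sigma/4$ has bounded gaps. For such $n\ge0$ convexity gives
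$$d(g^{-n}c(t),c(t))\le n\,d(x,gx)+\sigma t/4.$$
For large $t$ we have $f_H(c(t))>3\sigma t/4$. So $c(t)\in g^nH$ for all such $n$ with $n\,d(x,gx)\le\sigma t/2$. This proves the claim.

Let $\eta_1,\dots,\eta_m$ be an $r/2$-net in $G\xi$. For $h\in G$ we have $r_{h\alpha}(h\xi)=r$, so $r_{h\alpha}(\eta_i)\ge r/2$ for some $i$. By Lemma \ref{packing} the chains $h\alpha$ which satisfy this for a given $i$ represent at most $4/r^2$ tails. So the tail of $\alpha$ has a finite orbit, and Proposition \ref{zero} holds in the second case as well.

\subsection{The alternative}

\begin{proof}[Proof of Theorem \ref{main}]
If the drift of $\mu$ is positive then Theorem \ref{drift} gives an undistorted free subgroup. If it is zero then Proposition \ref{zero} gives a tail $\theta$ whose stabilizer has finite index. This stabilizer maps onto $\Z$ by Lemma \ref{character} and fixes a point of $\partial X$ by Lemma \ref{boundary}.
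\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The stabilizers of all points are finite, so (1) follows from Theorem \ref{main}.

For (2) suppose that $G$ contains no free semigroup of rank two. By Lemma \ref{finite} the subgroup $G_0$ fixing every tail in $\Theta(G)$ has finite index. Let $N$ be the kernel of the homomorphism $G_0\to\Z^{\Theta(G)}$ with coordinates $\chi_\theta$. In a finitely generated group without free semigroups of rank two, the kernel of a homomorphism to $\Z$ is finitely generated \cite{LMR}. Applying this repeatedly we see that $N$ is finitely generated.

Suppose that $N$ is infinite. Then it has no fixed point, and it has no free subgroup of rank two. By Theorem \ref{drift} and Proposition \ref{zero} there is a tail $\theta\in\Theta(N)$. The set $\Theta(N)$ is finite by Lemma \ref{finite}, and it is $G_0$-invariant because $N$ is normal in $G_0$. Hence $\theta\in\Theta(G)$. But $\theta$ is a tail of an element of $N$, and $\chi_\theta$ is positive on this element, contrary to the definition of $N$. So $N$ is finite. Thus $G_0$ is a finitely generated finite-by-abelian group, and $G$ is virtually abelian.
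\end{proof}

\end{document}
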